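\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Stability for the total $Q^\prime$-curvature]{Quantitative stability for the total $Q^\prime$-curvature of a CR three-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Case and Yang proved that the standard sphere uniquely maximizes the total $Q^\prime$-curvature among compact pseudo-Einstein three-manifolds with nonnegative Paneitz operator and nonnegative CR Yamabe constant. Under the same hypotheses, we show that the deficit in their inequality controls the square of the uniform distance from the CR structure to the standard one, modulo contact diffeomorphisms. The constant is universal and the exponent is optimal.
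\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Much of the global theory of CR three-manifolds is modeled on four-dimensional conformal geometry. One example is Gursky's theorem~\cite{Gursky} that the round sphere has the largest total $Q$-curvature among conformal four-manifolds with nonnegative Yamabe constant. To obtain its CR counterpart, Case and Yang~\cite{CaseYang} introduced the $Q^\prime$-curvature
\[ Q_4^\prime = 2\Delta_bR - 4|A_{11}|^2 + R^2 \]
of a pseudo-Einstein contact form, whose integral is a CR invariant. They proved that if $(M^3,J,\theta)$ is compact and pseudo-Einstein, with nonnegative Paneitz operator and nonnegative CR Yamabe constant, then
\begin{equation}
\label{eqn:deficit}
\delta := 16\pi^2 - \int_M Q_4^\prime\,\theta\wedge d\theta \geq 0,
\end{equation}
and that $\delta=0$ only for the standard CR three-sphere.

This theorem has since been refined in several ways. Case, Cheng and Yang~\cite{CaseChengYang} expressed $\delta$ in terms of the Green's function of the CR Yamabe operator. Takeuchi~\cite{Takeuchi} showed that the Paneitz operator of an embeddable CR three-manifold is always nonnegative, and extended~\eqref{eqn:deficit} to $Q$-flat contact forms. Case and Yang~\cite{CaseYangSphere} showed that if $\delta<8\pi^2$ and every finite cover of $M$ is embeddable, then $M$ is contact diffeomorphic to the standard sphere. These results do not say whether a small deficit forces the \emph{CR structure} to be close to the standard one. The second variation at the sphere was studied by Cheng and Lee~\cite{ChengLee} and by Hirachi, Marugame and Matsumoto~\cite{HMM}, but it applies only to structures already known to be close to the sphere in a strong norm.

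In this article we answer this question with the optimal rate. Let $Z_1=\bar z_2\partial_{z_1}-\bar z_1\partial_{z_2}$ span the standard CR structure of $S^3\subset\bC^2$. Given $\phi\in C^\infty(S^3;\bC)$ with $|\phi|<1$, let $J_\phi$ be the CR structure spanned by $Z_1+\phi Z_{\bar1}$. We set
\[ \dist(M,J) := \inf\Bigl\{ \sup_{S^3}|\phi| \colon (M,J)\text{ is CR equivalent to }(S^3,J_\phi) \Bigr\}, \]
and $\dist(M,J):=1$ if there is no such $\phi$. Equivalently, define the \emph{dilatation} of a contact diffeomorphism as the largest ratio of the two singular values of its differential on the contact planes. Then $\dist(M,J)=\frac{K-1}{K+1}$, where $K$ is the infimum of the dilatations of the coorientation-preserving contact diffeomorphisms $S^3\to M$.

\begin{thm}
\label{thm:main}
There is a universal constant $c>0$ such that every compact connected pseudo-Einstein manifold $(M^3,J,\theta)$ with nonnegative Paneitz operator and nonnegative CR Yamabe constant satisfies
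\begin{equation}
\label{eqn:main}
\int_M Q_4^\prime\,\theta\wedge d\theta \leq 16\pi^2 - c\,\dist(M,J)^2 .
\end{equation}
The exponent $2$ cannot be lowered, even for strictly convex hypersurfaces in $\bC^2$.
\end{thm}

The hypotheses are exactly those of~\cite[Theorem~1.1]{CaseYang}. Nothing is assumed about the topology of $M$, about its covers, or about the size of its curvature. The estimate is also critical. To second order at the sphere, $\delta$ measures two horizontal derivatives of $\phi$ in $L^2$, and the corresponding Folland--Stein space just fails to embed in $L^\infty$. The contact diffeomorphism therefore has to be chosen with care. In this respect Theorem~\ref{thm:main} resembles the $C^0$ estimate of De Lellis and M\"uller~\cite{DeLellisMuller} for nearly umbilical surfaces. We do not estimate the derivatives of $\phi$, nor do we find the best value of $c$.

We construct the contact diffeomorphism by working in a filling of $M$. Given a K\"ahler surface with $\Ric=-6g$, we write $W:=\Rm-\Rm_0$, where $\Rm_0$ is the algebraic curvature tensor of constant holomorphic sectional curvature $-4$.

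\begin{thm}
\label{thm:filling}
There are universal positive constants $\delta_0$, $c_1$ and $C_k$ with the following property. If $(M^3,J,\theta)$ is as in Theorem~\ref{thm:main} and $\delta\leq\delta_0$, then $M$ bounds a Stein domain $X$ diffeomorphic to the four-ball, and the complete K\"ahler--Einstein metric of $X$ satisfies
\[ \int_X|W|^2=c_1\delta \qquad\text{and}\qquad |\nabla^kW|(x)\leq C_k\|W\|_{L^2(B(x,1))} \]
for all $x\in X$ and $k\geq0$.
\end{thm}

There are three steps in the proofs. The first is to show that $M$ is simply connected. The difficulty, pointed out in~\cite{CaseYangSphere}, is that the Paneitz operator of a cover of $M$ need not be nonnegative. In its place we use a scale-invariant relative of the divergence identity of Jerison and Lee~\cite{JerisonLee88}.

The second step is to show that the K\"ahler--Einstein metric does not collapse. For Poincar\'e--Einstein metrics the Yamabe constant of the boundary is known to prevent collapse~\cite{LiQingShi}. Here we use a monotonicity formula for the Green's function, in the spirit of Colding~\cite{Colding} and Munteanu~\cite{Munteanu}.

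The third step is to carry a geodesic sphere out to infinity by a contact flow, estimating the dilatation as in Kor\'anyi and Reimann~\cite{KoranyiReimann}. The natural bound for the rate of distortion is small in $L^2$ along each ray, whereas we need smallness in $L^1$. A Hamiltonian correction can cancel the distortion along one ray through each unit ball, and a minimax argument shows that a suitable average of such corrections works for all rays at once. The idea of using gauge freedom to repair a critical embedding is due to Bourgain and Brezis~\cite{BourgainBrezis}; see~\cite{WangYung} for the Heisenberg group. The telescoping argument we use for the dual estimate is close to one of Ayoush, Stolyarov and Wojciechowski~\cite{ASW}.

Section~\ref{sec:bg} fixes conventions and records two consequences of the hypotheses. The three steps are carried out in Sections~\ref{sec:pi1}, \ref{sec:filling} and~\ref{sec:flow}. In Section~\ref{sec:sharp} we show that the exponent is optimal and complete the proof of Theorem~\ref{thm:main}.

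\section{CR Geometry}
\label{sec:bg}

We use the conventions of~\cite{CaseYang}. We compute in a unitary frame, indicate covariant derivatives by subscripts, and write $A=A_{11}$. Thus $\Delta_bf=-f_{1\bar1}-f_{\bar11}$ and
\begin{equation}
\label{eqn:commute}
f_{1\bar1}-f_{\bar11}=if_0, \qquad f_{01}-f_{10}=Af_{\bar1}, \qquad f_{11\bar1}-f_{1\bar11}=if_{10}+Rf_1 .
\end{equation}
The Paneitz operator is $P_4f=4(P_1f)_{\bar1}$, where $P_1f=f_{\bar111}+iAf_{\bar1}$. It is a real operator. If $\hat\theta=e^\sigma\theta$, then
\begin{equation}
\label{eqn:change}
e^\sigma\hat R=R+2\Delta_b\sigma-2|\sigma_1|^2, \qquad e^\sigma|\hat A|=|A+i\sigma_{11}-i\sigma_1^2| .
\end{equation}
The CR Yamabe operator is $4\Delta_b+R$, and $Y$ denotes the CR Yamabe constant. The standard contact form $\theta_0$ on $S^3$ has $R=2$ and volume $4\pi^2$. The letters $c$ and $C$ denote positive universal constants, which may change from line to line.

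Until Section~\ref{sec:sharp}, $(M,J,\theta)$ is as in Theorem~\ref{thm:main} and $\delta\leq8\pi^2$. Since $P_4\geq0$, it follows from~\cite[Proposition~6.1]{CaseYang} that every contact form $\hat\theta$ satisfies
\begin{equation}
\label{eqn:basic}
16\pi^2-\delta\leq\int_M\bigl(\hat R^2-4|\hat A|^2\bigr)\,\hat\theta\wedge d\hat\theta .
\end{equation}
Applying this to a CR Yamabe minimizer, which exists by~\cite{CMY,JerisonLee87}, gives $Y^2\geq8\pi^2$. In particular, $Y\geq2\pi$.

Fix $q\in M$ and let $G>0$ be the Green's function of the CR Yamabe operator with pole $q$. Choose pseudohermitian normal coordinates at $q$, with Heisenberg norm $\varrho$ and dilations $D_\lambda$. As $\lambda\to0$, the structures $D_\lambda^\ast(J,\lambda^{-2}\theta)$ converge smoothly to the Heisenberg group, and $\lambda^2G\circ D_\lambda\to a\varrho^{-2}$ smoothly away from the origin for some $a>0$ (cf.\ \cite{CMY,JerisonLee87}). We equip $N:=M\setminus\{q\}$ with the scalar-flat contact form $G^2\theta$. The torsion bound in the next lemma also follows from the formula of~\cite{CaseChengYang}.

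\begin{lem}
\label{lem:blowup}
On $N$ it holds that $4\|A\|_2^2\leq\delta$, and $Y\|f\|_4^2\leq8\|f_1\|_2^2$ for all real $f\in C_0^\infty(N)$.
\end{lem}

\begin{proof}
The second claim is the definition of $Y$. For the first, let $\eta>0$. Near a point, $\theta_0$ is a multiple $1+O(\varrho^2)$ of a flat contact form. Cutting off the error on a small ball changes $R$ by a bounded amount on that ball. Sending the point to infinity and dilating, we obtain a smooth function $U>0$ on the Heisenberg group such that $U=a\varrho^{-2}$ for $\varrho\geq1$ and $U^2$ times the flat contact form has $\int R^2\leq16\pi^2+\eta$.

Define $U_\lambda$ on $M$ to be $\lambda^{-2}U\circ D_{1/\lambda}$ where $\varrho\leq\lambda$ and $G$ outside $\{\varrho\leq2\lambda\}$, interpolating by a fixed cutoff function of $\varrho/\lambda$. Apply~\eqref{eqn:basic} to $U_\lambda^2\theta$ and let $\lambda\to0$. This gives $16\pi^2-\delta\leq16\pi^2+\eta-4\|A\|_2^2$.
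\end{proof}

\section{Scalar-flat contact forms and the fundamental group}
\label{sec:pi1}

The goal of this section is the following result.

\begin{prop}
\label{prop:pi1}
If $\delta$ is smaller than a universal constant, then $M$ is simply connected.
\end{prop}

A nontrivial finite cover of $N$ has several ends, and hence carries nonconstant bounded harmonic functions. We estimate these using a pointwise inequality.

\begin{lem}
\label{lem:identity}
Suppose that $R=0$ and that $f$ is real with $\Delta_be^f=0$. Given a constant $\tau>0$, set
\[ x=|f_1|^2, \quad \kappa=-f_{1\bar1}, \quad D=f_{11}-2f_1^2, \quad \Gamma=-P_1f, \quad \psi=\arg(\kappa+\tau)\in(-\tfrac\pi2,\tfrac\pi2) . \]
Then
\begin{align}
\label{eqn:div1}
\Real\bigl(Df_{\bar1}+2xf_1+3i\psi\Gamma\bigr)_{\bar1} & \geq |D|^2-2|A|x-\tfrac34\bigl(|A|+|D|+\tau\bigr)^2, \\
\label{eqn:div2}
\Real\bigl(fxf_1\bigr)_{\bar1} & = x^2+f\Real\bigl(Df_{\bar1}^2\bigr) .
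\end{align}
\end{lem}

\begin{proof}
The equation for $f$ says that $\Real\kappa=x$, so $\psi$ is well-defined. By the definitions,
\[ x_1=Df_{\bar1}+\kappa f_1, \qquad \bar\kappa_1=\Gamma+iAf_{\bar1}, \qquad \kappa_1=2x_1-\bar\kappa_1, \]
where $\bar\kappa_1$ is the derivative of $\bar\kappa$. By~\eqref{eqn:commute} we have $if_0=\bar\kappa-\kappa$ and $f_{11\bar1}=3\bar\kappa_1-4x_1-iAf_{\bar1}$. Hence $D_{\bar1}=3\Gamma-4Df_{\bar1}+2iAf_{\bar1}$. It follows that
\begin{align*}
(Df_{\bar1})_{\bar1} & = |D|^2+3\Gamma f_{\bar1}-2Df_{\bar1}^2+2iAf_{\bar1}^2, \\
\Real(xf_1)_{\bar1} & = \Real\bigl(Df_{\bar1}^2\bigr), \\
i\psi_{\bar1} & = \frac{(x+\tau)(\bar\Gamma-i\bar Af_1)}{|\kappa+\tau|^2}-\frac{\bar Df_1-\tau f_{\bar1}}{\bar\kappa+\tau}-f_{\bar1} .
\end{align*}
The second line gives~\eqref{eqn:div2}. Set $y=(x+\tau)^{1/2}|\Gamma|/|\kappa+\tau|$. Since $\Gamma_{\bar1}$ is real and $x+\tau\leq|\kappa+\tau|$, the third line gives
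\[ \Real(3i\psi\Gamma)_{\bar1}\geq3y^2-3y\bigl(|A|+|D|+\tau\bigr)-3\Real(\Gamma f_{\bar1}) . \]
Adding these formulae and minimizing over $y$ yields~\eqref{eqn:div1}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pi1}]
Suppose that $\pi_1(M)$ is nontrivial. It is residually finite~\cite{AFW}, so $M$ has a connected regular cover $\tilde M$ of finite degree at least two. Let $q_j$ be the preimages of $q$, let $G_j$ be the Green's functions of $\tilde M$ with these poles, and let $\tilde N$ be the induced cover of $N$. The lift of $G$ is $\sum G_j$. Thus the functions $u_j:=G_j/\sum_kG_k$ satisfy $\Delta_bu_j=0$ on $\tilde N$. They are positive and nonconstant, they sum to one, and they are permuted by the deck group.

At each end of $\tilde N$, the function $u_j$ is $O(\varrho^2)$ or $1+O(\varrho^2)$. With respect to the scalar-flat contact form, its horizontal derivatives of order $k\geq1$ are $O(\varrho^{2+k})$. A dyadic shell has volume $O(\varrho^{-4})$, and a cutoff function on it has horizontal gradient $O(\varrho)$. Hence all the integrals below converge, and the terms produced by cutting off the ends tend to zero.

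Let $v=\sum\pm u_j$ for any choice of signs, and apply Lemma~\ref{lem:identity} to $f=\log(1+v/2)$. Since $|f|\leq1$, integrating~\eqref{eqn:div2} gives $\|x\|_2\leq\|D\|_2$. Now integrate~\eqref{eqn:div1} against a cutoff function, let $\tau\to0$, and then remove the cutoff. This gives
\[ \|D\|_2^2\leq2\|A\|_2\|D\|_2+\tfrac34\bigl(\|A\|_2+\|D\|_2\bigr)^2, \]
whence $\|D\|_2\leq15\|A\|_2$. As $|v_1|^2\leq9x$, we find $\bigl\||v_1|^2\bigr\|_2\leq135\|A\|_2$ on $\tilde N$. The average of $|v_1|^2$ over all choices of signs is $e:=\sum|(u_j)_1|^2$, which descends to $N$. Therefore
\begin{equation}
\label{eqn:e_upper}
\|e\|_{L^2(N)}\leq135\|A\|_{L^2(N)}\leq68\sqrt\delta .
\end{equation}

For a lower bound, consider $s:=\sum u_j(1-u_j)=1-\sum u_j^2$. It descends to $N$, is $O(\varrho^2)$, and satisfies $|s_1|^2\leq4e$. Lemma~\ref{lem:blowup} gives $Y\|s\|_4^2\leq32\int_Ne$. If $F$ is a polynomial with $F(0)=F(1)=0$, then integrating $F(u_j)\Delta_bu_j$ by parts shows that $\int_{\tilde N}F^\prime(u_j)|(u_j)_1|^2=0$. Taking $F^\prime(t)=1-30t^2(1-t)^2$ and summing over $j$, we obtain
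\[ \int_Ne\leq30\int_Ns^2e\leq30\|s\|_4^2\|e\|_2\leq\frac{960}{Y}\|e\|_2\int_Ne . \]
Hence $\|e\|_2\geq\pi/480$, which contradicts~\eqref{eqn:e_upper} when $\delta$ is small.
\end{proof}

\section{The K\"ahler--Einstein filling}
\label{sec:filling}

In this section we prove Theorem~\ref{thm:filling}. By Proposition~\ref{prop:pi1} and Perelman's solution of the Poincar\'e Conjecture, we may assume that $M$ is diffeomorphic to $S^3$.

Since $P_4\geq0$ and $Y>0$, the manifold $M$ is embeddable~\cite{CCY}. It therefore bounds a strictly pseudoconvex domain $X$ in a complex surface~\cite{Lempert}, and we may take $X$ to be minimal. A minimal filling deforms to a Stein filling~\cite{BdO}, and every Stein filling of $S^3$ is diffeomorphic to the four-ball~\cite{Eliashberg}. Thus $X$ is diffeomorphic to the four-ball. In particular it contains no compact curves, so it is Stein, and there is a holomorphic volume form near $\overline X$.

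Let $\rho$ be a smooth defining function, positive in $X$, which solves Fefferman's equation for this volume form up to an error $O(\rho^3)$. By~\cite{ChengYau,LeeMelrose}, $X$ has a complete K\"ahler metric with $R_{i\bar j}=-3g_{i\bar j}$ such that, near $M$,
\begin{equation}
\label{eqn:cheng_yau}
g_{i\bar j}=(-\log\rho+w)_{i\bar j}, \qquad |\nabla^kw|=O(\rho^2)\quad\text{for all }k\geq0 .
\end{equation}
We normalize the Riemannian metric so that $\Ric=-6g$. The formula of Burns and Epstein~\cite{BurnsEpstein} (see also~\cite[Theorem~1.2]{CaseYang} and~\cite{Marugame}) states that
\[ \int_X\Bigl(c_2-\frac13c_1^2\Bigr)=\chi(X)-\frac1{16\pi^2}\int_MQ_4^\prime\,\theta\wedge d\theta, \]
where the integrand on the left is formed from the Chern forms of $g$. That integrand is a positive universal multiple of $|W|^2$, and $\chi(X)=1$. Thus $\int_X|W|^2$ is a positive universal multiple of $\delta$. To deduce a pointwise bound, we must rule out collapse.

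\begin{prop}
\label{prop:volume}
For every $x\in X$ it holds that $\Vol B(x,1)\geq cY^2$.
\end{prop}

\begin{proof}
To avoid logarithmic terms at the boundary, we cut off $w$ on the region $e^{-k-1}\leq\rho\leq e^{-k}$. For large $k$ this gives a K\"ahler metric which equals $g$ where $\rho\geq e^{-k}$, equals $(-\log\rho)_{i\bar j}$ near $M$, and satisfies $|R_{i\bar j}+3g_{i\bar j}|=O(\rho^2)$ uniformly in $k$. We compute with this metric, in a unitary frame, with $\Delta f=f_{i\bar i}$.

Let $\mG=e^{-2u}$ be the Green's function with pole $x$, and set $h=u_iu_{\bar i}$, so that $\Delta u=2h$. Write the volume form as $dt\,d\mu_t$, with $\mu_t$ supported on $\{u=t\}$. The flux $\int\mG h\,d\mu_t$ is independent of $t$, and after multiplying $\mG$ by a universal constant it equals one.

Near $M$ we have $\mG\in\rho^2C^\infty(\overline X)$ by~\cite{EMM}; see also~\cite{HPT}. Since $\Delta\rho^s=s(s-2)\rho^s+O(\rho^{s+1})$, comparison with the subsolution $\rho^2+\rho^{5/2}$ shows that $\mG/\rho^2>0$ on $M$. Comparison with the supersolution $\rho^{3/2}$ shows that $\mG=O(\rho^{3/2})$ on a fixed collar, uniformly in $k$. Indeed, $\mG$ stays bounded on the inner boundary of the collar, since otherwise a normalized limit would be a nonzero harmonic function on $X$ vanishing at $M$.

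\emph{Step 1: Monotonicity.} Define
\[ V_i=e^{-u}\bigl(3u_{i\bar j}u_j+u_{ij}u_{\bar j}+(3-5h)u_i\bigr), \qquad \alpha=u_{i\bar j}u_{\bar i}u_j, \qquad \beta=\Real(u_{ij}u_{\bar i}u_{\bar j}) . \]
Then $\Real(h_iu_{\bar i})=\alpha+\beta$, and commuting derivatives gives
\begin{align*}
\Real(u_{i\bar j}u_j)_{\bar i} & = |u_{i\bar j}|^2+2(\alpha+\beta), \\
\Real(u_{ij}u_{\bar j})_{\bar i} & = |u_{ij}|^2+2(\alpha+\beta)+R_{i\bar j}u_{\bar i}u_j .
\end{align*}
Consequently
\[ e^u\Real(V_i)_{\bar i}=3|u_{i\bar j}-hg_{i\bar j}|^2+|u_{ij}+u_iu_j|^2+(R_{i\bar j}+3g_{i\bar j})u_{\bar i}u_j . \]
The gradient estimate for positive harmonic functions gives $h\leq C$ outside $B(x,1)$. The volume form has size $\rho^{-3}d\rho$ near $M$, so the last term contributes $O\bigl(\int_0^{e^{-k}}\rho^{-1/4}d\rho\bigr)$ to the integral of $\Real(V_i)_{\bar i}$. Hence the flux
\[ \Phi(t):=\int e^{-u}\bigl(3\alpha+\beta+3h-5h^2\bigr)\,d\mu_t \]
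of $V$ is nondecreasing, up to an error which tends to zero as $k\to\infty$.

\emph{Step 2: The flux at infinity.} Near $M$ write $\hat\rho:=e^{-u}=e^\sigma\rho$, with $\sigma$ smooth up to $M$. Let $\theta=i\partial\rho|_M$ and $\hat\theta=e^\sigma\theta$. The transverse curvature of Fefferman's defining function equals $R/2$ on $M$ (see~\cite{Seshadri}). The formulae of Graham and Lee~\cite{GrahamLee} for the metric and its Laplacian therefore give
\begin{align*}
h & = 1+\rho\bigl(-\tfrac12R+2\sigma_\rho+|\sigma_1|^2\bigr)+O(\rho^2), \\
\Delta u & = 2+\rho\bigl(\tfrac12\Delta_b\sigma+\sigma_\rho\bigr)+O(\rho^2),
\end{align*}
where $\sigma_\rho$ is the derivative along the real part of their transverse vector field. We eliminate $\sigma_\rho$ using $\Delta u=2h$. By~\eqref{eqn:change}, the result is $h=1+\frac16\hat R\hat\rho+O(\rho^2)$.

The gradient of $u$ is $\rho$ times a vector field which is smooth up to $M$. Hence $\alpha=h+O(\rho^2)$ and $\alpha+\beta=-\frac16\hat R\hat\rho+O(\rho^2)$, so that
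\[ 3\alpha+\beta+3h-5h^2=-\hat R\hat\rho+O(\rho^2) . \]
As $t\to\infty$, the measures $\mG\,d\mu_t$ converge to $c_0\hat\theta\wedge d\hat\theta$ for a universal $c_0>0$. Thus $\hat\theta$ has volume $1/c_0$, and
\begin{equation}
\label{eqn:flux_limit}
-\lim_{t\to\infty}\Phi(t)=c_0\int_M\hat R\,\hat\theta\wedge d\hat\theta\geq c_0^{1/2}Y .
\end{equation}

\emph{Step 3: The flux near the pole.} Let $t_0$ be the supremum of $u$ on $B(x,1)$. The heat kernel lower bound of Li and Yau~\cite{LiYau} gives $\mG\geq c/\Vol B(x,1)$ on $B(x,1)$; that is, $e^{2t_0}\leq C\Vol B(x,1)$.

Let $\chi$ be a cutoff function supported in $(t_0,t_0+3)$ and equal to one on $[t_0+1,t_0+2]$. Multiply the Bochner formula
\[ \Delta h=|u_{i\bar j}|^2+|u_{ij}|^2+4(\alpha+\beta)+R_{i\bar j}u_{\bar i}u_j \]
by $\chi(u)^2\mG$ and integrate by parts. Using $h\leq C$, $|\nabla h|\leq Ch^{1/2}|\nabla^2u|$ and $\int\mG h\,d\mu_t=1$, we obtain $\int\chi(u)^2\mG|\nabla^2u|^2\leq C$. It follows that
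\[ \int_{t_0+1}^{t_0+2}|\Phi(t)|\,dt\leq Ce^{t_0}\leq C\bigl(\Vol B(x,1)\bigr)^{1/2} . \]
Combining this with Step~1 and~\eqref{eqn:flux_limit}, and letting $k\to\infty$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filling}]
Only the pointwise estimate remains. Since $\Ric=-6g$ and $Y\geq2\pi$, Proposition~\ref{prop:volume} gives a universal Sobolev inequality on unit balls. As $g$ is Einstein and $\Rm_0$ is parallel, $W$ satisfies an equation of the form $\nabla^\ast\nabla W=\Rm_0\ast W+W\ast W$. When $\|W\|_2$ is small, Moser iteration (cf.\ \cite{Anderson}) bounds $|W|$ on $B(x,1/2)$ by $C\|W\|_{L^2(B(x,1))}$. Interior estimates for the same equation then bound the derivatives of $W$.
\end{proof}

\section{Construction of the contact diffeomorphism}
\label{sec:flow}

Let $X$ be as in Theorem~\ref{thm:filling} and set $\eps:=\|W\|_{L^2(X)}$. We take $\eps$ smaller than a universal constant. Then $X$ is simply connected with sectional curvature at most $-1/4$.

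Fix $p\in X$ and let $\bS$ be the unit sphere of $T_pX$. We write
\[ r=d(p,\cdot), \qquad \nu=\nabla r, \qquad S=\nabla\nu, \qquad \Sigma_t=\{r=t\}, \qquad \gamma_\omega(t)=\exp_p(t\omega) \]
for $\omega\in\bS$. By Hessian comparison, $S\geq\frac12$ on $\nu^\perp$. Hence each $\Sigma_t$ is strictly pseudoconvex, with contact distribution $H=\{\nu,J\nu\}^\perp$. Its CR structure is the oriented conformal class of $g|_H$. We will construct contact diffeomorphisms
\[ S^3\longrightarrow\Sigma_1\longrightarrow\Sigma_T\longrightarrow M . \]

\subsection{Geodesic spheres}

We measure the curvature near $x$ by the function $m\geq0$ with
\[ m(x)^2:=\int_Xe^{-d(x,y)}|W(y)|^2\,dy . \]
From the definition and Theorem~\ref{thm:filling},
\begin{equation}
\label{eqn:m_pointwise}
m\leq\eps, \qquad m(x)\leq e^{d(x,x^\prime)/2}m(x^\prime), \qquad |\nabla^kW|\leq C_km .
\end{equation}
Moreover, for every $\omega\in\bS$ and every $1$-separated set $\{x_i\}\subset X$,
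\begin{equation}
\label{eqn:m_sums}
\int_0^\infty m(\gamma_\omega(t))^2\,dt\leq2\eps^2, \qquad \sum_im(x_i)^{10}\leq C\eps^{10} .
\end{equation}
The first bound holds because $d(\gamma_\omega(t),y)\geq|t-r(y)|$. For the second, H\"older's inequality gives $m(x)^{10}\leq\eps^8\int e^{-5d(x,y)}|W(y)|^2dy$, while $\sum_ie^{-5d(x_i,y)}\leq C$ because balls of radius $t$ have volume at most $Ce^{3\sqrt2\,t}$.

Let $S_0$ be the endomorphism equal to $0$ on $\nu$, to $2\coth2r$ on $J\nu$, and to $\coth r$ on $H$. This is the value of $S$ in the complex hyperbolic plane. Set $\Xi:=S-S_0$.

\begin{lem}
\label{lem:spheres}
On $\{r\geq1/2\}$ it holds that $|\nabla^k\Xi|\leq C_km$ for all $k\geq0$. Moreover, there is a contact diffeomorphism $S^3\to\Sigma_1$ with dilatation at most $1+C\eps$.
\end{lem}

\begin{proof}
In normal coordinates, the Jacobi equation determines $g$ and $J$ from the components of the curvature in a radially parallel unitary frame. By~\eqref{eqn:m_pointwise}, on $B(p,2)$ they differ from the complex hyperbolic ones by at most $C_km(p)$ in $C^k$. This proves the first claim for $1/2\leq r\leq1$. Together with Gray's stability theorem, it also proves the second claim.

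For $r\geq1$, subtracting the Riccati equations for $S$ and $S_0$ gives
\begin{equation}
\label{eqn:riccati}
\nabla_\nu\Xi+S\Xi+\Xi S_0=-W(\cdot,\nu)\nu .
\end{equation}
Hence $\frac{d}{dt}|\Xi|\leq-|\Xi|+Cm$ along $\gamma_\omega$. Since $m(\gamma_\omega(s))\leq e^{(t-s)/2}m(\gamma_\omega(t))$ for $s\leq t$, integration gives $|\Xi|\leq Cm$.

Suppose the estimate holds for orders less than $k$. Then $\nu$ and $S_0$ have bounded derivatives up to order $k$. Differentiating~\eqref{eqn:riccati} gives
\[ |\nabla_\nu\nabla^k\Xi+\mathcal S\nabla^k\Xi|\leq C_km, \]
where $\mathcal S$ is the sum of the actions of $S$ on the $k+2$ arguments of $\nabla^k\Xi$. Differentiating $\Xi\nu=0$ shows that the components of $\nabla^k\Xi$ with $\nu$ in one of the two arguments of $\Xi$ are bounded by $C_km$. On the remaining components $\mathcal S\geq1$, so the argument used for $k=0$ applies.
\end{proof}

Let $d_t$ be the intrinsic distance of $\Sigma_t$, regarded as a distance on $\bS$. Since $\frac12\leq S\leq3$ on $\nu^\perp$ when $r\geq1$,
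\begin{equation}
\label{eqn:expansion}
e^{(t-s)/2}d_s\leq d_t\leq e^{3(t-s)}d_s \qquad\text{for }1\leq s\leq t .
\end{equation}

\subsection{A selection lemma}

Fix $T>1$ and a maximal $1$-separated subset $\{x_i\}$ of the shell $\{1\leq r\leq T\}$. Write $x_i=\gamma_{\omega_i}(t_i)$ and $m_i=m(x_i)$. There is a universal constant $L$ such that $d_{t_i}(\omega,\omega_i)\leq L$ whenever $\gamma_\omega$ meets $B(x_i,4)$. For $t_i\geq5$ this follows by projecting a short path radially to $\Sigma_{t_i}$, and otherwise $\Sigma_{t_i}$ has bounded diameter. Set
\[ \Omega_i=\{\omega\in\bS\colon d_{t_i}(\omega,\omega_i)\leq L\}, \qquad k_i(\omega,\omega^\prime)=\min\{1,d_{t_i}(\omega,\omega^\prime)\} . \]
The bounds~\eqref{eqn:m_sums} do not control $\sum_{i\colon\omega\in\Omega_i}m_i$. The following lemma is the substitute.

\begin{lem}
\label{lem:selection}
There are probability measures $\pi_i$ on $\bS$ such that
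\[ \sum_{i\colon\omega\in\Omega_i}m_i\int k_i(\omega,\omega^\prime)\,d\pi_i(\omega^\prime)\leq C\eps \qquad\text{for every }\omega\in\bS, \]
with $C$ independent of $T$.
\end{lem}

\begin{proof}
Let $\Omega_i^\prime$ and $\Omega_i^{\prime\prime}$ be defined like $\Omega_i$, with radii $L+1$ and $L+2$. Choose continuous functions $\psi_i\colon\bS\to[0,1]$ which equal one on $\Omega_i$ and vanish outside $\Omega_i^\prime$. Given probability measures $\mu$ and $\pi_i$, set
\[ a_i=\iint\psi_i(\omega)k_i(\omega,\omega^\prime)\,d\pi_i(\omega^\prime)\,d\mu(\omega) . \]
The finite sum $\sum m_ia_i$ is affine and weakly continuous in $\mu$, and also in the family $(\pi_i)$. By the minimax theorem, it suffices to find for each $\mu$ a family $(\pi_i)$ with $\sum m_ia_i\leq C\eps$. By~\eqref{eqn:m_sums} and H\"older's inequality, it is enough to arrange that $\sum a_i^{1+b}\leq C$, where $b=1/9$.

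Let $M_i=\mu(\Omega_i^{\prime\prime})$. If $M_i=0$, then $a_i=0$ for any choice of $\pi_i$. Otherwise we take $\pi_i=M_i^{-1}\mu|_{\Omega_i^{\prime\prime}}$. Since $a_i\leq M_i$,
\begin{equation}
\label{eqn:ai}
a_i^{1+b}\leq\int_{\Omega_i^\prime}I_i(\omega)\,d\mu(\omega), \qquad I_i(\omega):=M_i^{b-1}\int_{\Omega_i^{\prime\prime}}k_i(\omega,\omega^\prime)\,d\mu(\omega^\prime) .
\end{equation}

Fix $\omega$. Let $F(t)=\mu\{\omega^\prime\colon d_t(\omega,\omega^\prime)\leq1\}$ for $t\geq1$, and $F(t)=1$ for $t<1$. This function is nonincreasing. If $\omega\in\Omega_i^\prime$, then~\eqref{eqn:expansion} gives
\[ F(t_i)\leq M_i\leq F(t_i-L^\prime), \qquad L^\prime:=2\log(2L+3) . \]
If $l$ is the least positive integer with $d_{t_i+l}(\omega,\omega^\prime)>1$, then $k_i(\omega,\omega^\prime)\leq e^{-(l-1)/2}$. Using this and then the concavity of $s\mapsto s^b$, we find
\begin{align*}
I_i(\omega) & \leq\sum_{l\geq1}e^{-(l-1)/2}M_i^{b-1}\bigl(M_i-F(t_i+l)\bigr) \\
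& \leq\frac1b\sum_{l\geq1}e^{-(l-1)/2}\bigl(F(t_i-L^\prime)^b-F(t_i+l)^b\bigr) .
\end{align*}
If $\omega\in\Omega_i^\prime$, then $x_i$ lies within distance $L+1$ of $\gamma_\omega(t_i)$. So each unit interval contains $t_i$ for at most $C$ such indices $i$. As $F^b$ is monotone with values in $[0,1]$, the sum over these indices telescopes:
\[ \sum_{i\colon\omega\in\Omega_i^\prime}I_i(\omega)\leq C\sum_{l\geq1}e^{-l/2}(l+L^\prime+1)\leq C . \]
Integrating with respect to $\mu$ and using~\eqref{eqn:ai} completes the proof.
\end{proof}

\subsection{The contact flow}

We now come to the main estimate.

\begin{prop}
\label{prop:flow}
For every $T>1$ there is a contact diffeomorphism $\Sigma_1\to\Sigma_T$ with dilatation at most $e^{C\eps}$.
\end{prop}

\begin{proof}
\emph{Step 1: Contact vector fields.} Let $\vartheta=g(J\nu,\cdot)$. For $Y,Y^\prime\in H$,
\[ d\vartheta(Y,Y^\prime)=(\tr_HS)\,g(JY,Y^\prime), \qquad d\vartheta(\nu,Y)=g(\Xi Y,J\nu) . \]
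Given a real function $h$, there is therefore a unique section $U$ of $H$ such that
\[ V_h:=\nu+hJ\nu+U \qquad\text{satisfies}\qquad \bigl(d\vartheta(V_h,\cdot)+dh\bigr)|_H=0 . \]
Since $V_hr=1$ and $(\mathcal L_{V_h}\vartheta)|_H=0$, the flow of $V_h$ restricts to contact diffeomorphisms $\Sigma_1\to\Sigma_t$. Let $E_h$ be the tracefree part of $(\mathcal L_{V_h}g)|_H$. If two vectors $Y,Y^\prime\in H$ are transported along a flow line, then the derivative of $\log(|Y|/|Y^\prime|)$ is at most $C|E_h|$. It thus suffices to choose $h$ so that
\begin{equation}
\label{eqn:goal}
\int_1^T|E_h|\,dt\leq C\eps \qquad\text{along every flow line of }V_h .
\end{equation}

We have $E_h=E_0+\mD h$, where $\mD$ is a linear second-order operator which differentiates only along the spheres $\Sigma_t$. By Lemma~\ref{lem:spheres}, the coefficients of $\mD$ and their derivatives are bounded. Since $S_0|_H$ is a multiple of the identity, the same lemma gives
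\begin{equation}
\label{eqn:E0}
|E_0|+|\nabla E_0|\leq Cm, \qquad |V_h-\nu|\leq C\bigl(m+|h|+\bigl|dh|_H\bigr|\bigr) .
\end{equation}

\emph{Step 2: The choice of $h$.} Suppose that $h$ and $dh$ vanish at a point $y$ and that $\nabla^2h|_H$ is tracefree there. Then $\mD h(y)=\pm2(\tr_HS)^{-1}J\nabla^2h|_H$, and every tracefree symmetric form on $H_y$ arises in this way. Cutting off a quadratic polynomial in normal coordinates, we obtain for each $y$ with $r(y)\geq1$ a function $h_y$, depending smoothly on $y$ and supported in $B(y,1/2)$, such that
\[ E_0(y)+\mD h_y(y)=0, \qquad \|h_y\|_{C^3}\leq Cm(y) . \]

Let $\{\chi_i\}$ be a smooth partition of unity on the shell, with $\chi_i$ supported in $B(x_i,2)$ and $|d\chi_i|\leq C$. Given $\omega^\prime\in\bS$, define $h_{i,\omega^\prime}$ on the shell by
\[ h_{i,\omega^\prime}|_{\Sigma_t}=\chi_i(y)\,h_y|_{\Sigma_t}, \qquad y=\gamma_{\omega^\prime}(t) . \]
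On $\Sigma_t$, the tensor $\chi_iE_0+\mD h_{i,\omega^\prime}$ vanishes at $\gamma_{\omega^\prime}(t)$ and outside $B(x_i,3)$. Both it and its tangential derivative are bounded by $Cm_i$. With $\pi_i$ as in Lemma~\ref{lem:selection}, we take
\[ h=\sum_i\int h_{i,\omega^\prime}\,d\pi_i(\omega^\prime) . \]
This function is smooth, and $|V_h-\nu|\leq Cm$ by~\eqref{eqn:E0}. At a point $x=\gamma_\omega(t)$ of the shell,
\begin{equation}
\label{eqn:Eh}
|E_h(x)|\leq C\sum_{i\colon x\in B(x_i,3)}m_i\int\min\{1,d_t(\omega,\omega^\prime)\}\,d\pi_i(\omega^\prime) .
\end{equation}

\emph{Step 3: Integration along a flow line.} Write a flow line as $x(t)=\gamma_{\omega(t)}(t)$, and compare it with the ray in the direction $\omega:=\omega(T)$. By~\eqref{eqn:expansion},
\[ \ell(t):=d_t(\omega(t),\omega)\leq C\int_t^Te^{-(s-t)/2}m(x(s))\,ds\leq C\eps\leq1 . \]
In particular, $m(x(t))\leq Cm(\gamma_\omega(t))$. Young's inequality and~\eqref{eqn:m_sums} then give
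\begin{equation}
\label{eqn:shadow}
\int_1^Tm(x(t))\,\ell(t)\,dt\leq C\eps^2 .
\end{equation}
If $x(t)\in B(x_i,3)$, then $|t-t_i|\leq3$ and $\omega\in\Omega_i$, and
\[ \min\{1,d_t(\omega(t),\omega^\prime)\}\leq\ell(t)+Ck_i(\omega,\omega^\prime) . \]
The sum of the $m_i$ over these indices is at most $Cm(x(t))$. Integrating~\eqref{eqn:Eh} therefore yields
\[ \int_1^T|E_h(x(t))|\,dt\leq C\int_1^Tm(x(t))\,\ell(t)\,dt+C\sum_{i\colon\omega\in\Omega_i}m_i\int k_i(\omega,\omega^\prime)\,d\pi_i(\omega^\prime) . \]
Now~\eqref{eqn:goal} follows from~\eqref{eqn:shadow} and Lemma~\ref{lem:selection}.
\end{proof}

\subsection{Reaching the boundary}

The last step needs no uniformity in $X$.

\begin{lem}
\label{lem:boundary}
For large $T$ there are contact diffeomorphisms $\Sigma_T\to M$ whose dilatations tend to one as $T\to\infty$.
\end{lem}

\begin{proof}
Near $M$, set $\tilde r=-\frac12\log\rho$ and $b=r-\tilde r$. By~\eqref{eqn:cheng_yau}, $|\nabla\tilde r|=1+O(e^{-2\tilde r})$. Integrating this along geodesics from $p$ and along gradient lines of $\tilde r$ shows that $b$ is bounded.

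Let $x_j\to M$. Under the usual anisotropic rescaling at the boundary, $\rho/\rho(x_j)$ converges to the defining function of the Siegel domain. By~\eqref{eqn:cheng_yau}, a subsequence of $(X,g,J,x_j)$ converges smoothly to the complex hyperbolic plane, and $\tilde r-\tilde r(x_j)$ converges smoothly to a Busemann function $\tilde r_\infty$. By Lemma~\ref{lem:spheres}, we may also assume that $r-r(x_j)$ converges smoothly to a function $r_\infty$ with unit gradient. Its gradient lines are geodesics along which $\tilde r_\infty-t$ is bounded, so they are gradient lines of $\tilde r_\infty$. Hence $r_\infty=\tilde r_\infty$. Along a further subsequence, $b$ converges smoothly to a constant.

It follows that for large $T$ the sets $\{\tilde r+\lambda b=T\}$, $0\leq\lambda\leq1$, form a smooth family of compact strictly pseudoconvex hypersurfaces. As in the proof of Gray's theorem, add to the normal velocity of this family the unique complex-tangential vector field which makes the motion contact. The tracefree part of the variation of the metric on the contact planes depends continuously on finite jets of $g$, $J$, $d\tilde r$ and $b$. In each of the limits above it vanishes, because the motion is that of parallel horospheres at constant speed. It therefore tends to zero uniformly as $T\to\infty$.

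This gives contact diffeomorphisms from $\Sigma_T$ to $\{\rho=e^{-2T}\}$ with dilatation tending to one. The latter hypersurfaces converge smoothly to $M$ in $\overline X$, so another application of Gray's theorem completes the proof.
\end{proof}

\section{The stability inequality and its sharpness}
\label{sec:sharp}

To see that the exponent is optimal, we need a lower bound for $\dist$. We obtain one from the first eigenvalue of the sublaplacian, using Hersch's balancing argument.

\begin{prop}
\label{prop:example}
Let $M_t=\{z\in\bC^2\colon|z|^4+t|z_1z_2|^2=1\}$, with its induced CR structure $J_t$. For small $|t|$, the hypersurface $M_t$ is strictly convex and satisfies the hypotheses of Theorem~\ref{thm:main}. Its deficit $\delta(t)$ and its distance to the sphere satisfy
\[ \delta(t)\leq Ct^2, \qquad \dist(M_t,J_t)\geq c|t| . \]
\end{prop}

\begin{proof}
Strict convexity and positivity of the Webster curvature are open conditions, and $P_4\geq0$ by~\cite{Takeuchi}. The contact form which is volume-normalized with respect to $dz_1\wedge dz_2$ is pseudo-Einstein and depends smoothly on $t$. Thus $\delta(t)$ is smooth, nonnegative, and zero at $t=0$. Hence $\delta(t)\leq Ct^2$.

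For the second estimate, let $\theta$ be the contact form on $M_t$ whose Reeb flow is $z\mapsto e^{is}z$. It has volume $4\pi^2$, and~\eqref{eqn:commute} gives $\Delta_bz_j=z_j$. On the standard sphere, the first eigenvalues of $\Delta_b$ are $0$, $1$ and $2$, and the eigenvalue $1$ has multiplicity four. By continuity, $\Delta_b\geq\frac32$ on the orthogonal complement of $1,z_1,z_2,\bar z_1,\bar z_2$ in $L^2(M_t)$.

Let $f\colon M_t\to(S^3,J_\phi)$ be a CR equivalence with $k:=\sup|\phi|\leq\frac12$. Regarded as a map to $\bC^2$, it satisfies $|f_{\bar1}|\leq k|f_1|$. Composing with an automorphism of the standard sphere preserves this inequality, and by the usual degree argument we may arrange that $\int f=0$. We have $f^\ast\theta_0=\lambda\theta$ with $\lambda=|f_1|^2-|f_{\bar1}|^2$. Since $\int\lambda^2=4\pi^2$, it follows that $\int\lambda\leq4\pi^2=\int|f|^2$. Therefore
\[ \int|f_{\bar1}|^2\leq Ck^2, \qquad \int\langle\Delta_bf-f,f\rangle=\int\bigl(\lambda+2|f_{\bar1}|^2-|f|^2\bigr)\leq Ck^2 . \]

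Decompose $f=Bz+B^\prime\bar z+f^\perp$ orthogonally, with $B$ and $B^\prime$ constant matrices. The second inequality bounds the $L^2$ norms of $f^\perp$ and of its horizontal gradient by $Ck$. The first then gives $|B^\prime|\leq Ck$. As $|f|=1$, we conclude that $\bigl\||Bz|^2-1\bigr\|_{L^2(M_t)}\leq Ck$. Projecting radially to $S^3$, this becomes
\[ \bigl\||Bz|^2-(1+t|z_1z_2|^2)^{1/2}\bigr\|_{L^2(S^3)}\leq Ck . \]
The restrictions of Hermitian forms to $S^3$ form a finite-dimensional space which contains $1$ but not $|z_1z_2|^2$. Hence $k\geq c|t|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Decrease $\delta_0$ so that the results of Section~\ref{sec:flow} apply whenever $\delta\leq\delta_0$. In that case, compose the maps of Lemma~\ref{lem:spheres}, Proposition~\ref{prop:flow} and Lemma~\ref{lem:boundary}, all of which preserve the coorientation. As $T\to\infty$, we obtain contact diffeomorphisms $S^3\to M$ with dilatation at most $e^{C\eps}+o(1)$. By Theorem~\ref{thm:filling},
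\[ \dist(M,J)^2\leq C\eps^2\leq C\delta . \]
If instead $\delta>\delta_0$, then $\dist(M,J)^2\leq1\leq\delta/\delta_0$. This proves~\eqref{eqn:main}. Letting $t\to0$ in Proposition~\ref{prop:example} shows that~\eqref{eqn:main} fails for every exponent smaller than two.
\end{proof}

\end{document}
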